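\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}:}

\begin{document}

\title[Scattering for the Davey--Stewartson system]{Large data scattering for the non-integrable Davey--Stewartson system of gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all $L^2$ solutions of the hyperbolic-elliptic Davey--Stewartson system are global and scatter when the nonlocal term has the defocusing sign, whatever the local cubic term may be. The same holds in an explicit part of the focusing range. This covers packets of gravity waves on water of any depth. Integrability is not used. As an application, these systems have no concentration profiles and no generalized traveling waves in $L^2$.
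\end{abstract}
\maketitle

\section{Introduction}

This paper is about large solutions of the hyperbolic-elliptic Davey--Stewartson system \cite{DS},
\begin{equation}\label{ds}
\begin{cases}
i\partial_tu-\partial_1^2u+\partial_2^2u=c_1|u|^2u+c_2\,u\,\partial_1\varphi,\qquad (t,x)\in\R\times\R^2,\\
\partial_1^2\varphi+\alpha\,\partial_2^2\varphi=\partial_1|u|^2,
\end{cases}
\end{equation}
with $c_1,c_2\in\R$ and $\alpha>0$. The function $\partial_1\varphi$ is obtained from $|u|^2$ by the Fourier multiplier $\xi_1^2/(\xi_1^2+\alpha\xi_2^2)$. A solution on an interval $I$ is a function in $C(I:L^2)\cap L^4_{loc}(I:L^4)$ satisfying Duhamel's formula. Local solutions, and global ones for small data, were constructed by Ghidaglia and Saut \cite{GS1}. The energy has no sign and gives no bound on large solutions.

Escauriaza, Kenig, Ponce and Vega \cite{EKPV} asked how strongly a Schr\"odinger wave can concentrate at a blow up time, and how well it can stay localized around a moving point. With \eqref{ds} among their motivating models, they allowed non-elliptic dispersion and excluded profiles with sufficiently fast exponential decay. They noted that their non-elliptic blow up theorem is conditional, because it was not known whether blow up takes place. Our main result answers this underlying question for \eqref{ds} in a range of coefficients containing all gravity waves.

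\begin{theorem}\label{T1}
Let $\alpha>0$ and assume that
\begin{equation}\label{range}
|2c_1+c_2|>\tfrac54\,c_2,
\end{equation}
which is true in particular whenever $c_2<0$. Then for every $u_0\in L^2(\R^2)$ the system \eqref{ds} has a unique global solution with $u(0)=u_0$, and
\begin{equation}\label{bound}
\|u\|_{L^4(\R\times\R^2)}\le C(\|u_0\|_2)
\end{equation}
for a nondecreasing finite function $C(\cdot)$. The solution scatters: there are $u_\pm\in L^2$ with
$$
\lim_{t\to\pm\infty}\|u(t)-e^{it(\partial_2^2-\partial_1^2)}u_\pm\|_2=0.
$$
If $u_0\in H^k$, $k\in\Z^+$, then $\sup_t\|u(t)\|_{H^k}\le C_k(\|u_0\|_2)\|u_0\|_{H^k}$.
\end{theorem}

For gravity waves on water of finite depth the envelope equations, in the notation of \cite{AS}, are
$$
iA_t+\lambda A_{xx}+\mu A_{yy}=\chi|A|^2A+\chi_1A\Phi_x,\qquad \alpha\Phi_{xx}+\Phi_{yy}=-\beta(|A|^2)_x,
$$
with $\lambda<0$ and $\mu,\chi_1,\alpha,\beta>0$. After rescaling this is \eqref{ds} with $c_2<0$. Thus Theorem \ref{T1} applies at every depth.

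In the two problems of \cite{EKPV} no rate of decay is now needed.

\begin{corollary}\label{C1}
Assume \eqref{range}. Let $u$ solve \eqref{ds}, let $\psi\in L^2(\R^2)$, and let $y(t)$ be any path. Then $u\equiv0$ in each of the following cases:

(a) $|u(t,x)|\le\psi(x-y(t))$ for all $t\ge0$;

(b) $|u(t,x)|\le\lambda(t)^{-1}\psi\big((x-y(t))/\lambda(t)\big)$ for $0\le t<1$, where $\lambda(t)\to0$ as $t\uparrow1$.
\end{corollary}

We deduce Theorem \ref{T1} from a result for the equation
\begin{equation}\label{gen}
i\partial_tu+\tfrac12\nabla\cdot G\nabla u=u\,T(|u|^2),\qquad T=m(D),\quad x\in\R^2.
\end{equation}
Here $G$ is a real symmetric matrix with $\det G<0$, and $m\in C^\infty(\R^2\setminus\{0\})$ is real, even and homogeneous of degree zero.

\begin{theorem}\label{T2}
Assume that there is a positive definite symmetric matrix $Q$ with
\begin{equation}\label{hyp}
\dv_\xi\big(m(\xi)\,QG\xi\big)\ge0\qquad\text{for }\xi\ne0.
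\end{equation}
Then every maximal solution of \eqref{gen} with data in $L^2$ is global, satisfies \eqref{bound}, and scatters.
\end{theorem}

\underline{Remarks} (i) The system \eqref{ds} is integrable when $\alpha=1$ and $2c_1+c_2=0$. For water waves this is the shallow water limit. In this case, with $c_2<0$, large solutions were studied by inverse scattering by Sung \cite{Su} and Perry \cite{P}, among others, and Nachman, Regev and Tataru \cite{NRT} proved global well-posedness and scattering for all $L^2$ data. Theirs is the closest earlier result, and Theorem \ref{T1} gives a different proof of it. Whether the integrable behavior persists for other coefficients was investigated numerically by Klein and Saut \cite{KS}. We know of no earlier large data scattering theorem for a non-integrable system \eqref{ds} with $c_2\ne0$.

(ii) Some restriction on the coefficients is necessary, since Ozawa \cite{O} found a blow up solution in the integrable case with $c_2>0$. That case is the axis of the sector left out by \eqref{range}. We do not know whether the constant $5/4$ is optimal. Condition \eqref{hyp} is the sign condition in a virial identity, of the kind that Ghidaglia and Saut \cite{GS2} used to exclude traveling waves.

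(iii) For constant $m$, \eqref{gen} is the cubic hyperbolic Schr\"odinger equation. Large data scattering for it is stated as a conjecture in \cite{DMPS}; see also \cite{To} and the survey \cite{SW}. We need this case as an intermediate step and prove it in full. The reason is that hyperbolic rotations preserve the linear equation, and turn $m$ into a constant as they tend to infinity.

(iv) We follow the concentration-compactness scheme of \cite{KM,TVZ,KTV}. The profile decomposition is due to Dodson, Marzuola, Pausader and Spirn \cite{DMPS}, and rests on an estimate of Rogers and Vargas \cite{RV}. Long time Strichartz estimates were introduced by Dodson; see \cite{D2}. The interaction virial with a flattened scale function is also his \cite{D1}, building on \cite{CKSTT}.

\medskip
The main tool here is that in null coordinates the linear equation is a family of transport equations. The supremum along characteristics then gives a norm with loss-free bilinear estimates. In this norm conservation of mass controls the low frequencies on time intervals of any length. Together with \eqref{hyp} this forces a minimal counterexample to be self-similar, and we exclude that case without using the energy. For constant $m$ the minimal counterexample has two independent scales, and we exclude it by unique continuation from a null half-plane.

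Section 2 contains the long time estimate and other preliminary results. Theorem \ref{T2} is proved for constant $m$ in section 3, and in general in section 4. Theorem \ref{T1} and Corollary \ref{C1} are deduced in section 5. The minimal counterexamples are constructed in the appendix.

\section{Proof of Theorem \ref{T2}: preliminary results}

Condition \eqref{hyp} is preserved by linear changes of variables. So we may take $G=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and write the equation as
\begin{equation}\label{eq}
Lu\equiv i\partial_tu+\partial_1\partial_2u=F(u)\equiv u\,T(|u|^2).
\end{equation}
Let $U(t)=e^{it\partial_1\partial_2}$, and let $\|\cdot\|_{p,I}$ be the norm of $L^p(I\times\R^2)$. We omit $I$ when it is clear. Implicit constants may depend on $m$ and on $M=\|u_0\|_2$. We fix an even $\phi\in C_0^\infty((-2,2))$ with $\phi=1$ on $[-1,1]$.

We have the Strichartz estimate
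$$
\|w\|_{L^\infty_tL^2_x}+\|w\|_4+\|w\|_{L^3_tL^6_x}\lesssim\|w(t_0)\|_2+\|Lw\|_{4/3},
$$
and, by Plancherel, $\|u_1T(u_2u_3)\|_{4/3}\le\|m\|_\infty\prod\|u_j\|_4$. These give the usual local theory by contraction, as in \cite{GS1,TVZ}:
\begin{itemize}
\item Maximal solutions exist and are unique, also with data prescribed at $t=\pm\infty$. They conserve the $L^2$ norm and retain $H^k$ regularity.
\item A maximal solution with finite $L^4$ norm is global and scatters. For small data, $\|u\|_4\lesssim\|u_0\|_2$.
\item On a compact subinterval of its lifespan, the solution is a real analytic function of the data, with values in $C_tL^2_x\cap L^4$.
\item (Stability) If $\|v\|_{4,I}\le B$ and $\|Lv-F(v)\|_{4/3,I}+\|U(t-t_0)(u(t_0)-v(t_0))\|_{4,I}$ is small depending on $B$, then $u$ exists on $I$ and $\|u-v\|_{4,I}\le1$.
\end{itemize}

Let $\mathcal G$ be the group of unitary operators
$$
gf(x)=e^{i\vartheta+ix\cdot\xi}(N_1N_2)^{1/2}f\big(N_1(x_1-y_1),N_2(x_2-y_2)\big),\qquad N_1,N_2>0.
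$$
A sequence that leaves every compact subset of $\mathcal G$ tends weakly to zero. We call $g$ isotropic if $N_1=N_2$. To $g$ corresponds the map sending $u$ to
\begin{equation}\label{sym}
e^{i(\vartheta+x\cdot\xi-t\xi_1\xi_2)}(N_1N_2)^{\frac12}\,u\big(N_1N_2t,\,N_1(x_1-y_1-t\xi_2),\,N_2(x_2-y_2-t\xi_1)\big).
\end{equation}
This is a symmetry of \eqref{eq} if $g$ is isotropic or $m$ is constant. So is the time reversal $\overline u(-t,x)$. Exchanging $x_1$ and $x_2$ gives an equation of the same form.

A nonzero maximal solution $u$ on $(T_-,T_+)$ is \emph{almost periodic} if $u(t)\in g(t)\mathcal K$ for all $t$, with $g(t)\in\mathcal G$ and $\mathcal K$ a compact subset of $\{\|f\|_2=M\}$. We write $N_j(t)$, $y(t)$, $\xi(t)$ for the parameters of $g(t)$. The following is proved in the appendix.

\begin{proposition}\label{P1}
(a) If $m$ is constant and \eqref{bound} fails, there is an almost periodic solution.

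(b) If \eqref{bound} holds for all constant symbols and fails for $m$, there is an almost periodic solution with every $g(t)$ isotropic.
\end{proposition}

Let $u$ be one of these solutions; constants may then depend on $u$. For some $\delta>0$ the solutions with data in $\mathcal K$ form a compact set $\mathcal F\subset C([-\delta,\delta]:L^2)\cap L^4$. On the interval $|t'-t|\le\delta/(N_1N_2)(t)$, the solution $u$ is the image of an element of $\mathcal F$ under \eqref{sym} and a time translation. Hence, uniformly in such $t,t'$ and for $j=1,2$,
\begin{equation}\label{tight}
\int_{|x_j-y_j(t)-(t'-t)\xi_{3-j}(t)|>R/N_j(t)}|u(t')|^2dx+\int_{|\eta_j-\xi_j(t)|>RN_j(t)}|\widehat u(t')|^2d\eta\to0
\end{equation}
as $R\to\infty$. Also $g(t)^{-1}g(t')$ stays in a compact set, so $N_j(t')\sim N_j(t)$. Starting at any $t_0$ and taking steps of length $\delta/(N_1N_2)$ in both directions, we obtain intervals $J_n=[t_n,t_{n+1}]$, $n\in\Z$. They cover $(T_-,T_+)$, because $N_1N_2$ is locally bounded, and
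\begin{equation}\label{Jn}
N_j(t)\sim N_j(t_n)\ \text{ on }J_n,\qquad|J_n|\sim\frac1{(N_1N_2)(t_n)},\qquad\sup_n\|u\|_{4,J_n}<\infty.
\end{equation}

Next we introduce our norm. Let $\widetilde w(t,\eta,x_2)$ be the unitary Fourier transform of $w$ in $x_1$. It turns $L$ into $i(\partial_t+\eta\,\partial_2)$. Put
$$
w^\sharp(t,\eta,z)=\widetilde w(t,\eta,z+t\eta),\qquad\|w\|_*=\|w^\sharp\|_{L^2_{\eta,z}L^\infty_t(I)},\qquad\|w\|_{Z(I)}=\|w\|_{4,I}+\|w\|_*.
$$
Thus $w^\sharp(t)$ is the partial Fourier transform of $U(-t)w(t)$. For transport systems on the line, norms of this kind go back to Tartar \cite{Ta}. The norm $Z$ controls $L^\infty_tL^2_x$, is subadditive in $I$, and is invariant under translations and Galilean maps. Let $P^\zeta_{>K}$ be the sharp projection onto $|\eta-\zeta|>K$, and let $P_{>K}=P^0_{>K}=1-P_{\le K}$. These projections are uniformly bounded on $Z$ and on $L^p$, $1<p<\infty$.

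\begin{proposition}\label{P2}
If $I$ is compact, $t_0\in I$, $w\in C(I:L^2)$ and $Lw=f\in L^{4/3}$, then
$$
\|w\|_{Z(I)}\lesssim\|w(t_0)\|_2+\sup_{\|\psi\|_{Z(I)}\le1}\Big|\iint f\,\overline\psi\,dxdt\Big|\le\|w(t_0)\|_2+\|f\|_{4/3}.
$$
\end{proposition}

\begin{proof}
Free solutions satisfy the estimate. Splitting $I$ at $t_0$, it is enough to consider $I=[t_0,\tau]$ and $\mathcal Df=\int_{t_0}^tU(t-s)f(s)ds$, the other half being symmetric. The adjoint is $\mathcal D^*f=\int_t^\tau U(t-s)f(s)ds$. Put $\|f\|_{**}=\|f^\sharp\|_{L^2_{\eta,z}L^1_t}$. Both operators are bounded from $L^{4/3}$ to $L^4$, and trivially from $\|\cdot\|_{**}$ to $\|\cdot\|_*$.

The theorem of Christ and Kiselev \cite{CK} says that if a linear map $\mathcal T:L^p\to L^q$ is bounded, $p<q$, and the sets $E_t$ are nested, then $f\mapsto\sup_t|\mathcal T(1_{E_t}f)|$ is bounded from $L^p$ to $L^q$. We apply it to $\mathcal Tf=\int f^\sharp(s)ds$, which maps $L^{4/3}$ to $L^2_{\eta,z}$ by the Strichartz estimate. It shows that $\mathcal D$ and $\mathcal D^*$ are bounded from $L^{4/3}$ to $\|\cdot\|_*$. By duality they are bounded from $\|\cdot\|_{**}$ to $L^4$. Hence $\|\mathcal D^*h\|_Z\lesssim\min(\|h\|_{4/3},\|h\|_{**})$, and the identity $\langle\mathcal Df,h\rangle=\langle f,\mathcal D^*h\rangle$ finishes the proof.
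\end{proof}

In the next result nothing is assumed about $\|u\|_{4,I}$.

\begin{proposition}\label{P3}
Let $u$ solve \eqref{eq} on $I$, with $\|P_{>\theta}u\|_{Z(I)}\le\epsilon\le1$. Let $K\ge4\theta$ and $w=P_{>K}w$. Let $u',u''$ be spatial translates of $u$ or $\overline u$. Let $B(t,x)$ satisfy $|B|\le1$ and have its $x_1$-frequencies in $[-\theta,\theta]$. Then
\begin{align}
\|u'w\|_{2,I}&\lesssim\big((\theta/K)^{1/2}+\epsilon\big)\|w\|_Z,\label{bil}\\
\int_I\int|T(Bu'u'')|\,|w|^2dxdt&\lesssim(\theta/K+\epsilon)\|w\|_Z^2,\label{pot}\\
\|P_{>3K}u\|_Z&\lesssim\inf_{t\in I}\|P_{>3K}u(t)\|_2+(\theta/K+\epsilon)\|P_{>K}u\|_Z.\label{iter}
\end{align}
\end{proposition}

\begin{proof}
We may assume that $I$ is compact. For any $h\in Z$, any $\mu\in\R$ and almost every $c$, the substitution $z=c+(\mu-\eta)t$ gives
\begin{equation}\label{flux0}
\int_I\int|\eta-\mu|\,|\widetilde h(t,\eta,c+\mu t)|^2d\eta\,dt\le\|h\|_*^2.
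\end{equation}
Since $T(|u|^2)$ is real, smooth solutions satisfy
$$
\frac d{dt}\int_{x_2>c+\mu t}|u|^2dx=\int(\eta-\mu)|\widetilde u(t,\eta,c+\mu t)|^2d\eta.
$$
So the integral over $I$ of the right side has modulus at most $M^2$. This remains true for $L^2$ solutions by \eqref{flux0}, because they are limits in $Z(I)$ of smooth solutions. If $\mu\ge\theta$, the integrand is positive only where $\eta>\theta$, and by \eqref{flux0} that region contributes at most $\epsilon^2$. The case $\mu\le-\theta$ is symmetric. Therefore
\begin{equation}\label{flux}
\int_I\int|\eta-\mu|\,|\widetilde u(t,\eta,c+\mu t)|^2d\eta\,dt\le M^2+2\qquad\text{for }|\mu|\ge\theta\text{ and a.e. }c.
\end{equation}
Let $r_\kappa(t,x_2)=\int|P_{\le\kappa}u|^2dx_1$, with $\theta\le\kappa\le K/2$. By \eqref{flux}, $\int_Ir_\kappa(t,c+\mu t)dt\lesssim1/K$ when $|\mu|\ge K$. Hence, for every $c$,
\begin{equation}\label{rw}
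\iint r_\kappa(t,x_2+c)|w|^2dxdt=\iiint r_\kappa(t,z+c+t\eta)|w^\sharp|^2dt\,d\eta\,dz\lesssim K^{-1}\|w\|_*^2.
\end{equation}
As $|P_{\le\theta}u|^2\lesssim\theta r_\theta$ and $\|P_{>\theta}u\|_4\le\epsilon$, this proves \eqref{bil}, even for $K\ge2\theta$.

For \eqref{pot} write $u'=h'+g'$ and $u''=h''+g''$, with $h'=P_{\le2\theta}u'$ and $h''=P_{\le2\theta}u''$. By \eqref{bil} with $K=2\theta$, the function $u'u''-h'h''=g'u''+u'g''-g'g''$ has $L^2$ norm $O(\epsilon)$. It contributes $O(\epsilon\|w\|_4^2)$. Next, $m(\eta,\xi_2)=m(1,\xi_2/\eta)$ and $m(1,\cdot)-m(0,1)\in H^1(\R)$. So $m(\eta,D_2)$ is convolution with a measure $\sigma_\eta$ whose total variation is finite and independent of $\eta\ne0$. The $x_1$-frequencies of $Bh'h''$ lie in $[-5\theta,5\theta]$. Thus
$$
|T(Bh'h'')(t,x)|\lesssim\int_{|\eta|\le5\theta}\big(|\sigma_\eta|*(r'+r'')\big)(t,x_2)\,d\eta,
$$
where $r',r''$ are translates of $r_{2\theta}$. Now \eqref{rw} gives \eqref{pot}.

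Finally let $w=P_{>K}u$ and $l=u-w$. Since $P_{>3K}F(l)=0$,
$$
LP_{>3K}u=P_{>3K}\big[w\,T(|u|^2)+l\,T(|u|^2-|l|^2)\big].
$$
We pair this with $\psi=P_{>3K}\psi$. The first term is estimated by Cauchy--Schwarz and \eqref{pot}. The second is at most $C\|l\psi\|_2(\|uw\|_2+\|w\|_4^2)$, and we use \eqref{bil} and $\|w\|_4\lesssim\epsilon$. Both are $O\big((\theta/K+\epsilon)\|w\|_Z\|\psi\|_Z\big)$, so Proposition \ref{P2} gives \eqref{iter}.
\end{proof}

Now let $u\not\equiv0$ be any solution on a union of consecutive compact intervals $J_n$. Suppose that for some $\lambda_n>0$ and $\zeta_n\in\R$
\begin{equation}\label{H}
\sup_n\|u\|_{4,J_n}<\infty,\qquad\lim_{A\to\infty}\sup_n\sup_{t\in J_n}\|P^{\zeta_n}_{>A\lambda_n}u(t)\|_2=0.
\end{equation}
A \emph{block} is a union $I$ of finitely many consecutive $J_n$, and $\Lambda(I)$ is the sum of their $\lambda_n$. At a common endpoint \eqref{H} gives $|\zeta_{n+1}-\zeta_n|\lesssim\lambda_n+\lambda_{n+1}$. We always multiply the $\lambda_n$ by a constant so that $|\zeta_n-\zeta_{n'}|\le\Lambda(I)$ whenever $J_n,J_{n'}\subset I$.

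Interpolation with $L^3_tL^6_x$ shows that the limit in \eqref{H} also holds in $L^4(J_n\times\R^2)$. We have $\|P^\zeta_{>3K}F(u)\|_{4/3}\lesssim\|u\|_4^2\|P^\zeta_{>K}u\|_4$, so by Proposition \ref{P2}
$$
\omega(A)\equiv\sup_n\sup_{A'\ge A}\|P^{\zeta_n}_{>A'\lambda_n}u\|_{Z(J_n)}\to0\qquad\text{as }A\to\infty.
$$

\begin{proposition}\label{P4}
Assume \eqref{H}. For each $s\ge1$ there are $A_0\ge1$ and $C$ with the following properties.

(a) If $I$ is a block, $J_n\subset I$, $\Lambda=\Lambda(I)$ and $K\ge A_0\Lambda$, then
$$
\|P^{\zeta_n}_{>K}u\|_{Z(I)}\le\min\big\{1,\;C(\Lambda/K)^s+C\omega(\Lambda/\lambda_n)\big\}.
$$

(b) Suppose that $J_n$ is defined for all large $n$, that $\Lambda_n=\sum_{k\ge n}\lambda_k<\infty$, and that $\zeta_n\to0$. Let $I_n=\bigcup_{k\ge n}J_k$. Then
$$
\|P_{>K}u\|_{Z(I_n)}\le C(\Lambda_n/K)^s\qquad\text{for }K\ge2A_0\Lambda_n.
$$
\end{proposition}

\begin{proof}
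We first show that for every small $\epsilon$ there is $A$ such that
\begin{equation}\label{small}
\|P^{\zeta_n}_{>A\Lambda(I)}u\|_{Z(I)}\le\epsilon\qquad\text{for all blocks }I\supset J_n.
\end{equation}
Let $D$ be a large integer, let $\epsilon\le D^{-2}$, and let $A\ge D$ be such that $\omega(A/D)\le\epsilon/D$. We use induction on the number of intervals in $I$. By a Galilean map we may assume $\zeta_n=0$.

Lay the lengths $\lambda_k$ end to end on $[0,\Lambda)$ as half-open segments, and single out those containing a multiple of $\Lambda/D$. This splits $I$ into at most $2D$ pieces. Each piece is a single interval or a smaller block $I'$ with $\Lambda(I')\le\Lambda/D$. Put $\theta=2A\Lambda/D$. If $|\eta|>\theta$, then $|\eta-\zeta_k|>A\Lambda/D$ for all $J_k\subset I$. The choice of $A$ and the induction hypothesis therefore give $\|P_{>\theta}u\|_{Z(I)}\le CD\epsilon\le C/D$. Now we use \eqref{iter} twice, with $K=A\Lambda/9$ and $K=A\Lambda/3$. Since $\theta/K\le18/D$,
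$$
\|P_{>A\Lambda}u\|_{Z(I)}\le C\omega(A/3)+CD^{-2}\cdot D\epsilon\le C\epsilon/D.
$$
For $D$ large this proves \eqref{small}.

Given $s$, use \eqref{iter} with $\theta=A\Lambda$. Take $\epsilon$ small and then $A_0$ large, so that the coefficient of its last term is at most $3^{-s}$ for $K\ge A_0\Lambda$. Iteration gives (a). For (b), apply (a) to $J_n\cup\dots\cup J_k$ with center $\zeta_k$ and with $K/2$ in place of $K$, and let $k\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{T2}: the case of constant $m$}

In this section $F(u)=m|u|^2u$. Let $\chi=1_{\{x_1>0\}}$, and let $\Pi_\pm$ be the projections onto $\pm\xi_2>0$. In the variables $(x_1,\xi_2)$ the operator $U(t)$ translates $x_1$ by $t\xi_2$. So $\chi\Pi_\mp U(t)=\chi\Pi_\mp U(t)\chi$ for $\pm t\ge0$. We write Duhamel's formula for $\Pi_-u$ from $\tau_1$ and for $\Pi_+u$ from $\tau_2$. For $\tau_1\le t\le\tau_2$ this gives
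\begin{equation}\label{half}
\begin{aligned}
\chi u(t)={}&\chi\Pi_-U(t-\tau_1)\chi u(\tau_1)-i\chi\int_{\tau_1}^t\Pi_-U(t-s)F(\chi u)\,ds\\
&+\chi\Pi_+U(t-\tau_2)\chi u(\tau_2)+i\chi\int_t^{\tau_2}\Pi_+U(t-s)F(\chi u)\,ds.
\end{aligned}
\end{equation}
This is a closed equation for $\chi u$. It is a counterpart, with a sharp cutoff, of the estimate with exponential weights in \cite{KPV}. Half-planes are tilted by the Galilean maps
$$
u_\mu(t,x)=e^{-i\mu x_2}u(t,x_1+\mu t,x_2).
$$

\begin{proposition}\label{P5}
There are $\epsilon_0>0$ and $C_0\ge1$ with the following property. Let $u$ be a solution on $I=[\tau_1,\tau_2]$, let $\ell$ be an affine function, and let $H=\{x_1>\ell(t)\}$. If $\|1_Hu(\tau_j)\|_2\le\epsilon\le\epsilon_0$ for $j=1,2$, then
$$
\|1_Hu\|_{4,I}+\sup_{t\in I}\|1_Hu(t)\|_2\le C_0\epsilon.
$$
\end{proposition}

\begin{proof}
We may assume $\ell=0$. The function $X(r)=\|1_{\{x_1>r\}}u\|_{4,I}$ is continuous and tends to zero as $r\to\infty$. By translates of \eqref{half} and the Strichartz estimate, $X(r)\le C\epsilon+CX(r)^3$ for $r\ge0$. So $X(0)\le2C\epsilon$. Using \eqref{half} again we get the $L^2$ bound.
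\end{proof}

Suppose that \eqref{bound} fails, and let $u$ be the solution in Proposition \ref{P1}(a), with $t_0=0$. We reach a contradiction in four steps. Primes denote right derivatives.

\step{Step 1} There are a convex function $p_+$, a concave function $p_-$ and $k\in\Z^+$ such that $\|u(t)\|_{L^2(x_1>p_+(t))}\le\epsilon_0$ and $W=p_+-p_-$ satisfies
\begin{equation}\label{W}
W\sim1/N_1,\qquad W'(t_{n+k})-W'(t_n)\gtrsim N_2(t_n)\gtrsim|W'(t_n)|.
\end{equation}

\step{Proof of step 1} Fix $\epsilon>0$ with $C_0\epsilon\le\min(\epsilon_0,M/2)$. Choose $q(t)$ with $\|u(t)\|_{L^2(x_1>q(t))}=\epsilon$. Let $p_+$ be the convex envelope of $q$. Thus $p_+(t)$ is the infimum of the values at $t$ of the chords of $q$ over intervals containing $t$, degenerate ones included. By Proposition \ref{P5}, $p_+$ is finite and
$$
\epsilon\le\|u(t)\|_{L^2(x_1>p_+(t))}\le C_0\epsilon.
$$
Define $p_-$ in the same way on the left side.

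By compactness there is $c>0$ such that $\int|u(t)|^2dx\le\epsilon^2/2$ on every strip $\{r<x_1<r+c/N_1(t)\}$. The strip between $p_-$ and $p_+$ carries at least $M^2/2$, so $W\ge c/N_1$. Each of the two outer half-planes carries at least $\epsilon^2$, so $W\lesssim1/N_1$ by \eqref{tight}. Comparing $W'(t_n)$ with the difference quotients on $J_{n-1}$ and $J_n$ gives $|W'(t_n)|\lesssim N_2(t_n)$.

Let $\ell$ be the chord of $p_+$ on $I=[t_n,t_{n+k}]$, and let $H=\{x_1>\ell(t)\}$. Proposition \ref{P5} gives $\|1_Hu\|_{4,I}\le C_0\epsilon_0$. Suppose that $\ell-p_+\le c/N_1$ on $I$. Then $\|1_Hu(t)\|_2^2\ge\epsilon^2/2$. By \eqref{tight} and H\"older's inequality, $\int|1_Hu(t)|^4dx\gtrsim N_1N_2$. So $\|1_Hu\|_{4,I}^4\gtrsim k$, which is impossible for a large fixed $k$. Hence $\ell-p_+\gtrsim1/N_1(t_n)$ somewhere in $I$. Since $\ell-p_+\le|I|\,(p_+'(t_{n+k})-p_+'(t_n))$ and $-p_-$ is convex, \eqref{W} follows from \eqref{Jn}.

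\step{Step 2} After reversing time if necessary, $W$ is nondecreasing, and for some $\gamma>1$
\begin{equation}\label{exp}
N_1(t_{n'})\lesssim\gamma^{n-n'}N_1(t_n),\qquad N_2(t_{n'})\gtrsim\gamma^{n'-n}N_2(t_n)\qquad\text{for all }n\le n'.
\end{equation}

\step{Proof of step 2} Suppose that $W'(t_{n_0})\ge0$. For $n\ge n_0+k$, \eqref{W} gives $W'(t_n)\sim N_2(t_n)$. Hence
$$
W'(t_{n+k})\ge(1+c)W'(t_n),\qquad W(t_{n+1})\ge W(t_n)+|J_n|W'(t_n)\ge(1+c)W(t_n).
$$
This proves \eqref{exp} for $n\ge n_0+k$, with constants independent of $n_0$. So it is enough to show that $W$ is monotone. If it were not, this argument and its time reversal would give $N_2\to\infty$ at both ends of the lifespan. By step 1 with $x_1$ and $x_2$ exchanged, $1/N_2$ is comparable to a positive convex function. Such a function cannot tend to zero at both ends.

\step{Step 3} For each compact $J\subset(T_-,T_+)$, the map $\mu\mapsto u_\mu$ is real analytic from $\R$ to $C(J:L^2)\cap L^4(J\times\R^2)$.

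\step{Proof of step 3} As in the method of Hale and Raugel \cite{HR}, the high frequencies will inherit analyticity from the low ones. For $t\ge t_1$ consider the pseudo-conformal transform
$$
v(\tau,x)=t\,e^{-itx_1x_2}u(t,tx),\qquad\tau=-1/t.
$$
It solves \eqref{eq}, and its $L^4$ norm on $-1/J_n$ is $\|u\|_{4,J_n}$. The transform of $u_\mu$ is $v(\tau,x_1+\mu,x_2)$. By analytic dependence on the data, it suffices to prove that $\|\partial_1^kv(\tau)\|_2\lesssim k!$ for one $\tau$ and all $k$.

We have $\widetilde v(\tau,t\eta-x_2,x_2/t)=\widetilde u(t,\eta,x_2)$. By \eqref{tight} and \eqref{Jn}, $v$ therefore satisfies \eqref{H} on the intervals $-1/J_n$, $n\ge1$, with
$$
\zeta_n=t_n\xi_1(t_n)-y_2(t_n),\qquad\lambda_n=Ct_{n+1}N_1(t_n)\gtrsim1/N_2(t_n).
$$
By \eqref{exp},
$$
\sum_{n\ge1}\lambda_n\lesssim\sum_{j\ge0}\frac1{N_1(t_j)N_2(t_j)}\sum_{n\ge j}N_1(t_n)\lesssim\sum_{j\ge0}\frac1{N_2(t_j)}<\infty.
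$$
So $\zeta_n$ converges. After a Galilean map, which does not affect the bound we want, its limit is zero. Then Proposition \ref{P4}(b) applies to $v$ for every $s$.

Let $v_0=\phi(8D_1)v$, $v_1=v-v_0$ and $v_2=(1-\phi(D_1))v$, so that $v_1=v_2+\phi(D_1)v_1$. For each $k$ the norms $\|\partial_1^kv_1\|_{Z(I_n)}$ and $\|\partial_1^kv_2\|_{Z(I_n)}$ are finite and tend to zero as $n\to\infty$. On $I_n$ define the translation invariant seminorm
$$
\|h\|_Y=\sup\{\|hw\|_{2,I_n}:\ \|w\|_{Z(I_n)}\le1,\ w=P_{>1/8}w\}\le\|h\|_{4,I_n}.
$$
By \eqref{bil} with $\theta=\Lambda_n^{1/2}$, $\|v\|_Y\to0$ as $n\to\infty$. Given a small $\epsilon$, fix $n$ with $\|v\|_Y+\|v_1\|_Z\le\epsilon$, and put
$$
a_k=\big(\|\partial_1^kv_0\|_Y+\|\partial_1^kv_1\|_Z\big)/k!.
$$

The kernels of $\partial_1^k\phi(8D_1)$ and $\partial_1^k\phi(D_1)$ have $L^1$ norm $O(2^k)$, by Bernstein's inequality. So $\|\partial_1^kv_0\|_Y+\|\partial_1^k\phi(D_1)v_1\|_Z\lesssim2^k\epsilon$. Also $Lv_2=(1-\phi(D_1))(F(v)-F(v_0))$, and each cubic term in this difference contains a factor $v_1$ or $\overline{v_1}$. We apply Proposition \ref{P2} to $\partial_1^kv_2$, with the initial time tending to the right end of $I_n$. After using Leibniz' rule, we pair that factor with one of the other two, and the test function with the remaining one. This gives
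$$
a_k\le C\epsilon\,\frac{2^k}{k!}+C\sum_{i+j+l=k}a_ia_ja_l.
$$
Thus $S(r)=\sum_{k\le k_0}a_kr^k$ satisfies $S(0)\lesssim\epsilon$ and $S\le C\epsilon+CS^3$ on $[0,1]$. By continuity $S(1)\lesssim\epsilon$, uniformly in $k_0$. As $v_0$ has bounded $x_1$-frequencies, $\|\partial_1^kv(\tau)\|_2\lesssim k!$ on $I_n$.

\step{Step 4} $u\equiv0$.

\step{Proof of step 4} For $t\le0$ we have
$$
p_+(t)=p_-(t)+W(t)\le\ell(t)\equiv p_-(0)+p_-'(0)t+W(0).
$$
By step 1 and Proposition \ref{P5}, $u\in L^4(\{T_-<t<0,\ x_1>\ell(t)\})$. Let $\epsilon>0$ be small. We add a large constant to $\ell$, and then make $\ell=0$ by a translation in $x_1$ and one of the maps $u\mapsto u_\mu$. With $I=(T_-,0]$ we then have
$$
\|\chi u\|_{4,I}+\|\chi u(0)\|_2\le\epsilon.
$$
It follows that $\|\chi u_\mu(0)\|_2\le\epsilon$ for all $\mu$, and $\|\chi u_\mu\|_{4,I}\le\epsilon$ for $\mu\le0$.

By \eqref{exp}, $N_2(t)\to0$ as $t\downarrow T_-$. So $\widehat{u_\mu}(t)$ concentrates in strips of vanishing width, and $U(-t)u_\mu(t)\rightharpoonup0$. In \eqref{half} for $u_\mu$, $\mu\le0$, take $\tau_2=0$ and let $\tau_1\downarrow T_-$. The first term equals $\chi\Pi_-U(t)U(-\tau_1)u_\mu(\tau_1)$ and tends weakly to zero. Thus, for $\mu\le0$, the function $w=\chi u_\mu$ solves
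\begin{equation}\label{fix}
w=\chi\Pi_+U(t)\chi u_\mu(0)+\mathcal B\,F(w),
\end{equation}
where $\mathcal B:L^{4/3}(I\times\R^2)\to L^4(I\times\R^2)$ is a bounded linear operator independent of $\mu$.

For every $\mu\in\R$, equation \eqref{fix} has a unique solution $w(\mu)$ in the ball of radius $C\epsilon$ of $L^4(I\times\R^2)$. By step 3 and the implicit function theorem, $w(\mu)$ is real analytic in $\mu$. On each compact time interval $\chi u_\mu$ is also real analytic in $\mu$, and it equals $w(\mu)$ for $\mu\le0$. Hence $\chi u_\mu=w(\mu)$ for all $\mu$, and
$$
\|1_{\{x_1>\mu t\}}u\|_{4,I}\le C\epsilon\qquad\text{for all }\mu\in\R.
$$
Letting $\mu\to+\infty$ gives $\|u\|_{4,I}\le C\epsilon$. Since $\epsilon$ is arbitrary, $u\equiv0$. This contradiction proves Theorem \ref{T2} for constant $m$.

\section{Proof of Theorem \ref{T2}: the general case}

We first record the virial identities. Let $\Box=\nabla\cdot G\nabla$. Suppose that $v$ is smooth and $Lv=F(v)+e$. Then $\rho=|v|^2$ and $\mathbf j=G\,\Im(\overline v\nabla v)$ satisfy
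\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho+\dv\mathbf j&=2\Im(\overline ve),\\
\partial_t\mathbf j+\dv\Re(G\nabla v\otimes G\nabla\overline v)&=\tfrac14G\nabla\Box\rho-\rho\,G\nabla T\rho+G\,\Re(\overline e\nabla v-\overline v\nabla e).
\end{aligned}
\end{equation}
For a Lipschitz vector field $X$ and real $\rho$ put
$$
q_X(\rho)=-\int\rho\,X\cdot\nabla T\rho\,dx=\frac12\sum_j\int\rho\,[\partial_jT,X_j]\rho\,dx.
$$
By Calder\'on's theorem \cite{Ca}, $[\partial_jT,X_j]$ is bounded on $L^2$ with norm $O(\|\nabla X\|_\infty)$. So $q_X$ extends to $L^2$, vanishes for constant $X$, and
\begin{equation}\label{cald}
|q_X(\rho)|\lesssim\|\nabla X\|_\infty\|\rho\|_2^2.
\end{equation}
The Fourier transform of $\dv(GQx\,\rho)$ is $-QG\xi\cdot\nabla\widehat\rho$. Hence, by \eqref{hyp},
\begin{equation}\label{sign}
q_{GQx}(\rho)=\frac12\int\dv\big(m(\xi)QG\xi\big)|\widehat\rho(\xi)|^2d\xi\ge0.
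\end{equation}

Suppose that \eqref{bound} fails. By section 3 we may take the solution $u$ of Proposition \ref{P1}(b). Write $N(t)$ for the common value of its two scales, and $N^{(n)}=N(t_n)$. By \eqref{tight}, $u$ satisfies \eqref{H} in each of the directions $j=1,2$, with $\lambda_n=CN^{(n)}$ and $\zeta_n=\xi_j(t_n)$. We write $P^{(j)}_{>K}$ and $Z_j$ for the projections and norms in direction $j$.

\step{Step 1} There is $C_1$ such that
\begin{equation}\label{mor}
\sum_{n=n_1}^{n_2}N^{(n)}\le C_1\big(N^{(n_1)}+N^{(n_2)}\big)\qquad\text{for all }n_1\le n_2.
\end{equation}

\step{Proof of step 1} If not, there is a sequence of blocks $I=[t_{n_1},t_{n_2}]$, with $\Lambda=\Lambda(I)$, along which $N^{(n_1)}+N^{(n_2)}=o(\Lambda)$. In particular $n_2-n_1\to\infty$. We shall choose in turn $\epsilon$ small, $k$ large and $A$ large. The symbol $o(\cdot)$ refers to the limit along the blocks with these parameters fixed.

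On each block we normalize $\xi(t_{n_1})=0$, so that $|\xi(t_n)|\lesssim\Lambda$ for $n_1\le n\le n_2$. Put
$$
K=A\Lambda,\qquad P=\phi(D_1/K)\phi(D_2/K),\qquad v=Pu,\qquad e=PF(u)-F(Pu).
$$
By Proposition \ref{P4}(a) with $s=1$,
\begin{equation}\label{z}
\beta\equiv\max_{j=1,2}\|P^{(j)}_{>K/8}u\|_{Z_j(I)}\lesssim A^{-1}+o(1).
\end{equation}
Moreover Proposition \ref{P3} applies on $I$, in both directions, with $\theta=A_0\Lambda$. Note that $u-v=O(\beta)$ in $L^\infty_tL^2_x\cap L^4$.

\smallskip
\emph{The scale function.} For $n_1\le n\le n_2$ let
$$
b_n=\max_S\min_{n'\in S}N^{(n')},
$$
where $S$ ranges over the sets of $k$ consecutive integers in $[n_1,n_2]$ that contain $n$. By \eqref{Jn}, $C^{-k}N^{(n)}\le b_n\le N^{(n)}$. So $\Sigma\equiv\sum b_n\gtrsim C^{-k}\Lambda$. Each component of a set $\{n:b_n>r\}$ has at least $k$ elements. Integrating in $r$ we get $\sum|b_{n+1}-b_n|\le2\Sigma/k$.

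If $b_{n+1}>b_n$, the optimal $S$ for $n+1$ starts at $n+1$. Shifting it to the left gives $b_n\ge\min(N^{(n)},b_{n+1})$, and so $b_n=N^{(n)}$. The case $b_{n+1}<b_n$ is symmetric. Hence $b_n\sim b_{n+1}\sim N^{(n)}$ whenever $b_n\ne b_{n+1}$, with constants independent of $k$. Let $\nu(t)$ be affine on each $J_n$, with $\nu(t_n)=\epsilon b_n$. Then
\begin{equation}\label{nu}
\nu\lesssim\epsilon N,\qquad\int_I\nu N^2dt\sim\epsilon\Sigma,\qquad\int_I\frac{(\nu')^2}{\nu^3}dt\lesssim\frac{\Sigma}{\epsilon k}.
\end{equation}

\smallskip
\emph{The functional.} Let $|z|_Q=(Qz\cdot z)^{1/2}$. Let $\kappa\ge0$ be a nonzero Schwartz function depending only on $|z|_Q$, with $\widehat\kappa$ supported in the unit ball. Put $a=|\cdot|_Q*\kappa$. Then $a$ is even, all its derivatives of positive order are bounded, $D^2a$ is positive definite everywhere, and $D^2a(0)=c_0Q$ with $c_0>0$. The Hessian of $|\cdot|_Q$ at $z-z'$ annihilates $z-z'$, so
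\begin{equation}\label{azz}
D^2a(z)z\cdot z\lesssim\int\frac{|z'|^2}{|z-z'|}\kappa(z')\,dz'\lesssim1.
\end{equation}
For $x,y\in\R^2$ let $\Psi=v(t,x)v(t,y)$ and $\Omega=G(\nabla_x-\nabla_y)\Psi$. Below, derivatives of $a$ are evaluated at $\nu(t)(x-y)$. Define
$$
\mathcal M(t)=\iint\nabla a\cdot\Im(\overline\Psi\,\Omega)\,dxdy=2\iint\nabla a\cdot\mathbf j(x)\rho(y)\,dxdy.
$$
With $X_{\nu,y}(x)=\nu^{-1}G\nabla a(\nu(x-y))$, the identities \eqref{laws} give
\begin{equation}\label{dM}
\begin{aligned}
\mathcal M'={}&\nu\iint D^2a\,\Omega\cdot\overline\Omega+\nu'\iint D^2a\,(x-y)\cdot\Im(\overline\Psi\,\Omega)-\nu^3\iint\Box^2a\,|\Psi|^2\\
&+2\nu\int\rho(y)\,q_{X_{\nu,y}}(\rho)\,dy+\mathcal E,
\end{aligned}
\end{equation}
where $\mathcal E$ collects the terms containing $e$.

At the two endpoints of $I$, for any $R$,
$$
|\mathcal M|\lesssim\|(\nabla-i\xi(t))v\|_2\lesssim RN(t)+K\|\widehat u(t)\|_{L^2(|\eta-\xi(t)|>RN(t))}.
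$$
By \eqref{tight} and the choice of the blocks, $\int_I\mathcal M'dt=o(\Lambda)$.

\smallskip
\emph{The first line of \eqref{dM}.} By Cauchy--Schwarz and \eqref{azz}, it is at least
$$
\frac\nu2\iint D^2a\,\Omega\cdot\overline\Omega-C\frac{(\nu')^2}{\nu^3}-C\nu^3.
$$
We use Poincar\'e's inequality in the form
$$
\|h\|_{L^2(B_r)}\lesssim r\|\nabla h\|_{L^2(B_{2r})}+\|h\|_{L^2(B_{2r}\setminus B_r)},
$$
applied to $\Psi$ in the variable $x-y$, with $r=R/N(t)$. If $R$ is a large constant and $\beta$ is small, \eqref{tight} shows that $\Psi$ has small $L^2$ norm on $\{|x-y|>r\}$. Hence $\iint_{|x-y|<2r}|\Omega|^2\gtrsim N^2$. For small $\epsilon$ we have $\nu|x-y|\le1$ on this set. By \eqref{nu}, the integral over $I$ of the first line is at least
$$
c\,\epsilon\Sigma-C\Sigma/(\epsilon k)-C\epsilon^3\Sigma.
$$

\smallskip
\emph{The potential term.} As $\nu\to0$, $X_{\nu,y}\to c_0GQ(x-y)$ locally uniformly, with bounded Lipschitz constants. So $q_{X_{\nu,y}}(\rho)\to c_0q_{GQx}(\rho)$ for $\rho\in C_0^\infty$, and by \eqref{cald} for all $\rho\in L^2$. By dominated convergence the functionals
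$$
\Theta_\epsilon(\rho)=\int_{-\delta}^\delta\int|\rho(t,y)|\sup_{0<\nu\le C\epsilon}\big|q_{X_{\nu,y}}(\rho(t))-c_0q_{GQx}(\rho(t))\big|\,dydt
$$
tend to zero pointwise on $L^\infty_tL^1_x\cap L^2_{t,x}$ as $\epsilon\to0$. They are Lipschitz on bounded sets, uniformly in $\epsilon$. So their supremum $\Theta(\epsilon)$ over the compact set $\{|w|^2:w\in\mathcal F\}$ tends to zero. We undo the symmetry \eqref{sym} on each $J_n$, and use \eqref{sign} and $u-v=O(\beta)$. The integral over $I$ of the potential term is then at least $-C(\Theta(\epsilon)+\beta)\,\epsilon\Sigma$.

\smallskip
\emph{The truncation error.} We claim that $\int_I|\mathcal E|dt\lesssim K\beta^2$. We integrate by parts in the term containing $\nabla e$, and use $\|\mathbf j(t)\|_1\lesssim K$ and $\nu\le\theta\le K$. This writes $\mathcal E$ as a finite sum of real and imaginary parts of
\begin{equation}\label{err}
K\int B\,\big(PF(u)-F(Pu)\big)\,\overline{P'u}\,dx.
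\end{equation}
Here $P'$ is $P$ or $K^{-1}\partial_jP$, and $B(t,x)=O(1)$ has spatial frequencies of size at most $\nu$.

Write $u=l+w$ with $l=\phi(8D_1/K)\phi(8D_2/K)u$, and expand the quartic expression \eqref{err}. The frequencies of $l$ lie in $[-K/4,K/4]^2$, so $PF(l)-F(Pl)=0$. Next consider the terms with exactly one $w$, placed inside the bracket. In them the outer $P$ acts as the identity on $\overline BP'l$. Moreover, only frequencies of $w$ with $|\eta_j|\le3K/4+\nu<K$ contribute, and there $P=1$. So these terms cancel.

Every remaining term has at least two factors $w$. The operators $P$, $P'$ and $u\mapsto l$ have kernels with bounded $L^1$ norms. Likewise $w$ is a sum of convolutions of $P^{(1)}_{>K/8}u$ and $P^{(2)}_{>K/8}u$ with measures of bounded variation. So it suffices to estimate
$$
\int_I\Big|\int B'f_1f_2\,T(f_3f_4)\,dx\Big|\,dt,
$$
where $B'$ is a translate of $B$. Up to conjugation, each $f_i$ is a translate of $u$ or of some $P^{(j)}_{>K/8}u$, and at least two are of the second kind, which we call high. If each of the products $f_1f_2$ and $f_3f_4$ has a high factor, both are $O(\beta)$ in $L^2$, by \eqref{bil} or H\"older. Otherwise one product consists of two high factors and the other has none. We then let the self-adjoint operator $T$ fall on the latter, and use Cauchy--Schwarz and \eqref{pot}. In both cases the bound is $O(\beta^2)$, which proves the claim.

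\smallskip
Collecting the estimates and using \eqref{z},
$$
c\,\epsilon\Sigma\le C\big(\epsilon^2+\Theta(\epsilon)+A^{-1}+o(1)\big)\epsilon\Sigma+\frac{C\Sigma}{\epsilon k}+\frac{C\Lambda}{A}+o(\Lambda).
$$
Since $\Lambda\lesssim C^k\Sigma$, this is false when $\epsilon$, $k$ and $A$ are chosen in that order. This proves \eqref{mor}.

\step{Step 2} There is an almost periodic solution with isotropic $g(t)$, lifespan $(0,\infty)$, and $N(t)\sim t^{-1/2}$.

\step{Proof of step 2} By \eqref{mor}, the sums $S_k=\sum_{|n|\le k}N^{(n)}$ satisfy $S_k\le C_1(S_k-S_{k-1})$. So $N^{(n)}$ is unbounded, and by time reversal we may assume that it is unbounded as $n\to-\infty$. For $n_1\le n\le0$, \eqref{mor} gives $N^{(n)}\le C_1(N^{(n_1)}+N^{(0)})$. Hence $N^{(n)}\to\infty$ as $n\to-\infty$. For very negative $n$, the sum $R_n=N^{(n)}+\dots+N^{(0)}$ therefore satisfies
$$
N^{(n)}\le R_n\le2C_1N^{(n)},\qquad R_{n+1}\le\big(1-\tfrac1{2C_1}\big)R_n.
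$$
By \eqref{Jn}, $T_-$ is finite and $t_n-T_-\sim(N^{(n)})^{-2}$. We translate time so that $T_-=0$.

Let $\tau_k\downarrow0$. Let $u_k$ be $\tau_k^{1/2}u(\tau_kt,\tau_k^{1/2}x)$, followed by the translation and Galilean map that make the parameters $y$ and $\xi$ vanish at $t=1$. Along a subsequence $u_k(1)$ converges in $L^2$. Let $u_*$ be the maximal solution with this limit as its value at $t=1$. For each $t$ in its lifespan, continuous dependence gives $t>0$ and $u_k(t)\to u_*(t)$. Also $u_k(t)\in g_k\mathcal K$, with $g_k$ isotropic of scale comparable to $t^{-1/2}$. As $u_*(t)\ne0$, the $g_k$ stay in a compact set. So $u_*$ is almost periodic with $N(t)\sim t^{-1/2}$. It extends from any time $t$ for a time comparable to $t$ in both directions, so its lifespan is $(0,\infty)$.

\step{Step 3} The solution of step 2 does not exist.

\step{Proof of step 3} Call it $u$. Its times $t_n$ grow geometrically, so $\sum_{k\ge n}N^{(k)}\lesssim N^{(n)}$. After a Galilean map, $\xi(t_n)\to0$ as $n\to\infty$, and $|\xi(t_n)|\lesssim N^{(n)}$. Proposition \ref{P4}(b), with $s=2$ and in both directions, gives
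$$
\|\nabla u(t)\|_2\lesssim t^{-1/2}.
$$
By \eqref{tight}, $|y(t_{n+1})-y(t_n)|\lesssim t_n^{1/2}$. So $y(t_n)$ converges as $n\to-\infty$, and we may assume that the limit is the origin.

Let $h=\min(|x|,R)$. Then $\|hu(t_n)\|_2\to0$ as $n\to-\infty$. By the first identity in \eqref{laws}, $|\frac d{dt}\|hu\|_2^2|\lesssim\|hu\|_2\|\nabla u\|_2$, uniformly in $R$. Integrating, and letting $R\to\infty$, we get $\|xu(t)\|_2\lesssim t^{1/2}$. Heisenberg's inequality then gives $\|\nabla u(t)\|_2\gtrsim t^{-1/2}$.

Thus $\mathcal V(t)=\int Qx\cdot\mathbf j\,dx$ is bounded on $(0,\infty)$. On the other hand, by \eqref{laws} and \eqref{sign},
$$
\mathcal V'(t)=\int QG\nabla u\cdot G\nabla\overline u\,dx+q_{GQx}(|u|^2)\gtrsim\frac1t.
$$
To justify this identity one cuts off the vector field $Qx$, approximates by smooth solutions, and passes to the limit using \eqref{cald}. The two statements about $\mathcal V$ are incompatible. This completes the proof of Theorem \ref{T2}.

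\section{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}

\noindent\underline{Proof of Theorem \ref{T1}.} The system \eqref{ds} is \eqref{gen} with
$$
G=\operatorname{diag}(-2,2),\qquad m=c_1+c_2s,\qquad s=\frac{\xi_1^2}{\xi_1^2+\alpha\xi_2^2}\in[0,1].
$$
We have $\xi_1\partial_1s=-\xi_2\partial_2s=2s(1-s)$. For $Q=\operatorname{diag}(q_1,q_2)$ this gives
$$
\tfrac12\dv(m\,QG\xi)=q_2\big[c_1-c_2(s-2s^2)\big]-q_1\big[c_1+c_2(3s-2s^2)\big].
$$
If $c_2\le0$, take $q_1=q_2=1$; the right side is $-4c_2s(1-s)\ge0$. If $c_2>0$, then \eqref{range} says that $c_1>c_2/8$ or $c_1<-9c_2/8$. We have $s-2s^2\le1/8$ and $3s-2s^2\le9/8$. So we take $q_2=1$ and $q_1$ small in the first case, and $q_1=1$ and $q_2$ small in the second. Thus \eqref{hyp} holds and Theorem \ref{T2} applies.

For the $H^k$ bound, split $\R$ into $C(\|u_0\|_2)$ intervals on which $\|u\|_4$ is small. On each of them use the Strichartz estimate together with $\|\nabla^kF(u)\|_{4/3}\lesssim\|u\|_4^2\|\nabla^ku\|_4$. The latter follows from Leibniz' rule, H\"older's inequality and Gagliardo--Nirenberg.

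\medskip
\noindent\underline{Proof of Corollary \ref{C1}.} Approximate $u_+$ by integrable functions and use the $L^1\to L^\infty$ decay of free solutions. This gives $\sup_y\|u(t)\|_{L^2(|x-y|<R)}\to0$ as $t\to\infty$, for every $R$. In case (a) it follows that $\|u_0\|_2\le\|\psi\|_{L^2(|x|>R)}$ for all $R$, so $u\equiv0$. In case (b), $u(t)$ converges in $L^2$ as $t\uparrow1$. So its norm on balls of radius $R\lambda(t)$ tends to zero, and the same inequality follows.

\section{Appendix}

We prove Proposition \ref{P1} by the argument of \cite{TVZ}; for constant $m$ see also \cite{DMPS}. We use the profile decomposition of \cite[Section 5]{DMPS}, which is the following statement. Every bounded sequence in $L^2(\R^2)$ has a subsequence that can be written, for each $J$, as
$$
f_n=\sum_{j\le J}h_n^jf^j+r_n^J,\qquad h_n^j=g_n^jU(t_n^j),\quad g_n^j\in\mathcal G,\quad t_n^j\in\R,
$$
where
$$
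\lim_{J\to\infty}\limsup_{n\to\infty}\|U(t)r_n^J\|_4=0,\qquad\|f_n\|_2^2-\sum_{j\le J}\|f^j\|_2^2-\|r_n^J\|_2^2\to0.
$$
Moreover, for two different nonzero profiles, $(h_n^j)^{-1}h_n^k$ leaves every compact subset of the group $\{gU(t)\}$.

Let $\mathcal G'$ be $\mathcal G$ in case (a), and the isotropic subgroup in case (b). Let $M_c$ be the supremum of the numbers $M$ for which the solutions with $\|u_0\|_2\le M$ have uniformly bounded $L^4$ norms. Then $0<M_c<\infty$.

\step{Claim} Let $u_n$ be maximal solutions with $\limsup\|u_n(0)\|_2\le M_c$, whose $L^4$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ both tend to infinity. Then a subsequence of $u_n(0)$ converges in $L^2$ modulo $\mathcal G'$.

\step{Proof of the claim} We decompose $f_n=u_n(0)$. Passing to a subsequence, each $t_n^j$ converges in $[-\infty,\infty]$, and the ratio $N_1/N_2$ of the scales of $g_n^j$ converges in $[0,\infty]$.

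In case (a) put $m^j=m$. In case (b), if the ratio has a finite nonzero limit, we absorb it in $f^j$. Then $g_n^j$ is isotropic, and we put $m^j=m$. Otherwise we call the profile degenerate. We then let $m^j$ be the constant $m(1,0)$ or $m(0,1)$ to which $m(N_1\xi_1,N_2\xi_2)$ converges almost everywhere. Let $v^j$ be the maximal solution of the equation with symbol $m^j$ such that $\|v^j(t_n^j)-U(t_n^j)f^j\|_2\to0$.

Suppose that every profile is degenerate or has $\|f^j\|_2<M_c$. Then all the $v^j$ are global with finite $L^4$ norm, and $\sum\|v^j\|_4^4<\infty$ by the small data theory. Let $v_n^j$ be the image of $v^j(\cdot+t_n^j)$ under the map \eqref{sym} of $g_n^j$. Then
$$
|v_n^j|=|\det\mathcal A_n^j|^{1/4}\,|v^j|\circ\mathcal A_n^j
$$
for certain affine maps $\mathcal A_n^j$ of $\R^3$. By Plancherel and dominated convergence,
$$
T(|v_n^j|^2)-|\det\mathcal A_n^j|^{1/2}\,\big(m^j(D)|v^j|^2\big)\circ\mathcal A_n^j\to0\qquad\text{in }L^2(\R^3).
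$$
In particular $\|Lv_n^j-F(v_n^j)\|_{4/3}\to0$.

For $j\ne k$ the maps $\mathcal A_n^j(\mathcal A_n^k)^{-1}$ leave every compact subset of the affine group. If $\mathcal A$ is an affine map whose linear part has singular values $s_i$, and $B$ is a fixed ball, then
$$
|\det\mathcal A|^{1/2}\,|B\cap\mathcal A^{-1}B|\lesssim\prod_i\min(s_i,1/s_i)^{1/2}.
$$
The intersection is empty if the $s_i$ are bounded and the translation part is large. Approximating $v^j$ and $m^j(D)|v^j|^2$ by bounded functions of compact support, we deduce that
$$
\|v_n^jv_n^k\|_2+\|v_n^k\,T(|v_n^j|^2)\|_{4/3}\to0\qquad\text{for }j\ne k.
$$
Thus $w_n^J=\sum_{j\le J}v_n^j+U(t)r_n^J$ satisfies
$$
\sup_J\limsup_n\|w_n^J\|_4<\infty,\qquad\lim_J\limsup_n\|Lw_n^J-F(w_n^J)\|_{4/3}=0,
$$
and $w_n^J(0)-u_n(0)\to0$ in $L^2$. By stability $\|u_n\|_4$ is bounded, contrary to the hypothesis.

So some profile, say $f^1$, is not degenerate and has norm $M_c$. Then $u_n(0)-g_n^1U(t_n^1)f^1\to0$ in $L^2$, with $g_n^1\in\mathcal G'$. If $t_n^1\to\pm\infty$, the free evolution of $u_n(0)$ tends to zero in $L^4(\{\pm t\ge0\})$. By stability this again contradicts the hypothesis. Hence $t_n^1$ has a finite limit, and the claim is proved.

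\medskip
Take solutions with $\|u_n(0)\|_2\le M_c+1/n$ and $\|u_n\|_4\to\infty$, translated in time so that the claim applies. Let $u$ be the maximal solution whose data is the resulting limit. By stability its $L^4$ norm is infinite in both time directions, and $\|u(0)\|_2=M_c$. The claim, applied to time translates of $u$, shows that every sequence $u(\tau_n)$ has a subsequence that converges modulo $\mathcal G'$.

It follows that there are finitely many functions $f_1,\dots,f_p$ of norm $M_c$ such that each $u(t)$ has an image under $\mathcal G'$ within distance $M_c/2$ of one of them. Let $\mathcal K$ be the closure of the set of these images. A sequence of such images has a subsequence $g_nf_n'$, with $f_n'$ convergent, that stays within $M_c/2$ of one $f_i$. No subsequence of it tends weakly to zero, so the $g_n$ lie in a compact set. Therefore $\mathcal K$ is compact, and $u$ is almost periodic with $g(t)\in\mathcal G'$. This proves Proposition \ref{P1}.

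\begin{thebibliography}{99}

\bibitem{AS} M. J. Ablowitz and H. Segur, \emph{On the evolution of packets of water waves}, J. Fluid Mech. 92 (1979), 691--715.

\bibitem{Ca} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. USA 53 (1965), 1092--1099.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem{DS} A. Davey and K. Stewartson, \emph{On three-dimensional packets of surface waves}, Proc. Roy. Soc. London A 338 (1974), 101--110.

\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.

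\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016), 3435--3516.

\bibitem{DMPS} B. Dodson, J. L. Marzuola, B. Pausader and D. P. Spirn, \emph{The profile decomposition for the hyperbolic Schr\"odinger equation}, Illinois J. Math. 62 (2018), 293--320; corrected version arXiv:1708.08014.

\bibitem{EKPV} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, \emph{Unique continuation for Schr\"odinger evolutions, with applications to profiles of concentration and traveling waves}, Comm. Math. Phys. 305 (2011), 487--512.

\bibitem{GS1} J.-M. Ghidaglia and J.-C. Saut, \emph{On the initial value problem for the Davey--Stewartson systems}, Nonlinearity 3 (1990), 475--506.

\bibitem{GS2} J.-M. Ghidaglia and J.-C. Saut, \emph{Nonexistence of travelling wave solutions to nonelliptic nonlinear Schr\"odinger equations}, J. Nonlinear Sci. 6 (1996), 139--145.

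\bibitem{HR} J. K. Hale and G. Raugel, \emph{Regularity, determining modes and Galerkin methods}, J. Math. Pures Appl. 82 (2003), 1075--1136.

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006), 645--675.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{On unique continuation for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 56 (2003), 1247--1262.

\bibitem{KTV} R. Killip, T. Tao and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. 11 (2009), 1203--1258.

\bibitem{KS} C. Klein and J.-C. Saut, \emph{A numerical approach to blow-up issues for Davey--Stewartson II type systems}, arXiv:1406.1146.

\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. 220 (2020), 395--451.

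\bibitem{O} T. Ozawa, \emph{Exact blow-up solutions to the Cauchy problem for the Davey--Stewartson systems}, Proc. Roy. Soc. London A 436 (1992), 345--349.

\bibitem{P} P. A. Perry, \emph{Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\mathbb C)$}, J. Spectr. Theory 6 (2016), 429--481.

\bibitem{RV} K. M. Rogers and A. Vargas, \emph{A refinement of the Strichartz inequality on the saddle and applications}, J. Funct. Anal. 241 (2006), 212--231.

\bibitem{SW} J.-C. Saut and Y. Wang, \emph{On the hyperbolic nonlinear Schr\"odinger equations}, Adv. Contin. Discrete Models (2024), article 15.

\bibitem{Su} L.-Y. Sung, \emph{An inverse scattering transform for the Davey--Stewartson II equations, I--III}, J. Math. Anal. Appl. 183 (1994).

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. 20 (2008), 881--919.

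\bibitem{Ta} L. Tartar, \emph{Some existence theorems for semilinear hyperbolic systems in one space variable}, MRC Technical Summary Report, University of Wisconsin, 1980.

\bibitem{To} N. Totz, \emph{Global well-posedness of 2D non-focusing Schr\"odinger equations via rigorous modulation approximation}, J. Differential Equations 261 (2016), 2251--2299.

\end{thebibliography}

\end{document}
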